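\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Optimal Range Searching with Semialgebraic Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any $n$ points in $\R^d$, $d\ge2$, can be stored in $O(n)$ space so
that a range query with a semialgebraic set of constant complexity takes
$O(n^{1-1/d})$ time in the worst case. This removes the polylogarithmic factor
from the bound of Agarwal, Matou\v{s}ek, and Sharir, with the same
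$O(n^{1+\eps})$ expected preprocessing time. We prove a matching lower bound in
the semigroup model. For points on a $k$-dimensional variety of bounded degree,
$k\ge 2$, the query time drops to $O(n^{1-1/k})$.

In place of polynomial partitions we use cells of constant complexity, which we
count by a rank argument. The same method decomposes every arrangement of $N$
algebraic surfaces of bounded degree in $\R^d$ into $O(N^d)$ pieces of constant
complexity, which is optimal.
\end{abstract}

\section{Introduction}

\paragraph{Range searching.}
Write $\Gamma_{d,\Delta,s}$ for the family of subsets of $\R^d$ that are Boolean
combinations of at most $s$ sets $\{x\mid g(x)\ge0\}$, where each $g$ is a real
polynomial of degree at most $\Delta$. The input to
\emph{$\Gamma_{d,\Delta,s}$-range searching} is a set $P$ of $n$ points in $\R^d$
with weights in a commutative semigroup. A query specifies a range
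$\gamma\in\Gamma_{d,\Delta,s}$ and asks for the total weight of $P\cap\gamma$. We
want the smallest query time that is possible with $O(n)$ storage.

Throughout, $d\ge2$, $\Delta\ge1$, and $s$ are constants, on which the constants
in the asymptotic notation may depend. The model of computation is the real RAM,
with unit cost for a semigroup operation.

\paragraph{Previous work.}
For simplices, Matou\v{s}ek gave two structures of linear size. One has
$O(n\log n)$ preprocessing time and $n^{1-1/d}\log^{O(1)}n$ query
time~\cite{Ma92}; the other has $O(n^{1+\eps})$ preprocessing time and
$O(n^{1-1/d})$ query time~\cite{Ma93}. Chan~\cite{Chan} combined the advantages of
the two, with a query bound that holds with high probability. For linear storage
in the semigroup model, Chazelle~\cite{Ch89} proved a lower bound of
$\Omega(\sqrt n)$ for $d=2$ and of $\Omega(n^{1-1/d}/\log n)$ for $d\ge3$. Afshani
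and Cheng~\cite{AC} obtained $\Omega(n^{1-1/d})$ for reporting on a pointer
machine, and asked for a tight bound in the semigroup model.

For semialgebraic ranges, Agarwal and Matou\v{s}ek~\cite{AM} showed that query
time $O(n^{1-1/b+\eps})$ is achievable if arrangements of $N$ surfaces can be
decomposed into $O(N^b)$ pieces of constant complexity. Vertical decomposition
gives $O(N^{3+\eps})$ pieces for $d=3$ and $O(N^{2d-4+\eps})$ for
$d\ge4$~\cite{CEGS,Kol}. Polynomial partitioning~\cite{Guth,AAEZ} gives
$O(N^{d+\eps})$ pieces, whose complexity depends on the degrees of the
partitioning polynomials. See~\cite{AES} for a recent account.

Agarwal, Matou\v{s}ek, and Sharir~\cite[Theorem~1.4]{AMS} avoided the
decomposition problem by using the partitions of Guth and Katz~\cite{GK}. They
obtained $O(n)$ storage, $O(n^{1+\eps})$ expected preprocessing time, and
$O(n^{1-1/d}\log^Bn)$ query time, with $B$ superexponential in $d$. To our
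knowledge this is the best previous bound. Matou\v{s}ek and
Pat\'akov\'a~\cite{MP} reproved it with multilevel polynomial partitions, and
Tidor and Yu~\cite{TY} later found sharper multilevel partitions for
combinatorial applications. The factor $\log^Bn$ arises because a constant factor
is lost on each of the $\Theta(\log\log n)$ levels of a partition tree.

\paragraph{Our results.}
Let $\Pi$ be the space of real $d$-variate polynomials of degree at most $\Delta$,
and let $L=\dim\Pi$. As in the linearization method~\cite{YY,AM}, we embed $\R^d$
in $\R^{L-1}$ by the nonconstant monomials of degree at most $\Delta$, so that the
members of $\Pi$ become affine functions. A \emph{cell} is a subset of $\R^{L-1}$
given by at most $5L^2$ linear inequalities, strict or not. We say that $g\in\Pi$
\emph{crosses} a cell if $\sgn g\in\{-1,0,1\}$ is not constant on it. This can be
tested in constant time.

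Let $2\le k\le d$. We call $P\subset\R^d$ a \emph{$k$-dimensional point set} if it
lies on a complex algebraic variety of dimension $k$ whose irreducible components
have total degree bounded by a constant. Every point set is $d$-dimensional. Our
algorithms are given $k$, but not the variety. The first result extends
Matou\v{s}ek's partition theorem~\cite{Ma92}.

\begin{theorem}\label{t:partition}
Let $P$ be a $k$-dimensional set of $n$ points, and let $2\le r\le n$. In
$O(n\log r+r^{O(1)})$ expected time one can partition $P$ into $O(r)$ parts of size
at most $n/r$, and enclose each part in a cell, so that every $g\in\Pi$ crosses
$O(r^{1-1/k})$ of these cells.
\end{theorem}

A hierarchical form of this construction yields our main theorem. It makes no
general position assumption, and all query bounds are worst-case.

\begin{theorem}\label{t:main}
For every fixed $\eps>0$, the $\Gamma_{d,\Delta,s}$-range searching problem on any
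$n$ points in $\R^d$ has a solution with $O(n)$ storage, $O(n^{1+\eps})$ expected
preprocessing time, and $O(n^{1-1/d})$ query time.

More generally, for a $k$-dimensional point set and any $2\le\tau\le n$, there is
a solution with $O(n)$ storage, $O(n\log n+n\tau)$ expected preprocessing time,
and query time
\[
O\bigl(n^{1-1/k}(\log n/\log\tau)^B\bigr),
\]
where the constant $B$ does not depend on $\tau$.
\end{theorem}

The first statement is the case $k=d$, $\tau=n^\eps$ of the second. The choice
$\tau=2$ keeps a polylogarithmic factor, as in~\cite{AMS}, and lowers the
preprocessing time to $O(n\log n)$. Thus both of Matou\v{s}ek's bounds for
simplices hold for all semialgebraic ranges. We do not obtain $O(n\log n)$
preprocessing and optimal query time simultaneously. A reporting query costs an
additional $O(1)$ time per reported point.

The query time is best possible. In the semigroup model~\cite{Ch89}, a data
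structure stores the weights of a family $\G$ of subsets of $P$, and it answers a
query by writing $P\cap\gamma$ as a union of members of $\G$. The following bound
answers the question of Afshani and Cheng mentioned above.

\begin{theorem}\label{t:lower}
For every $n$ there is an $n$-point set $P\subset\R^d$ with the following
property. If $\sigma\ge1$ and $\G$ is a family of at most $\sigma n$ subsets of
$P$, then for some simplex $\gamma$ the set $P\cap\gamma$ is not a union of fewer
than $c_d\,n^{1-1/d}/\sigma$ members of $\G$. Here $c_d>0$ depends only on $d$.
\end{theorem}

Finally, our cells give an optimal answer to the decomposition problem.

\begin{theorem}\label{t:decomp}
For every set $\F\subset\Pi$ of $N\ge1$ polynomials, $\R^d$ can be partitioned into
$O(N^d)$ sets from $\Gamma_{d,\Delta,s_0}$, where $s_0=s_0(d,\Delta)$, so that each
member of $\F$ has constant sign on each set.
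\end{theorem}

Applying a cylindrical algebraic decomposition~\cite{BPR} to each set separately
gives $O(N^d)$ pieces of constant complexity that are homeomorphic to open cubes
of various dimensions. They need not form a cell complex, and the theorem says
nothing about the size of the vertical decomposition.

\paragraph{Roadmap of the paper.}
Section~\ref{s:pack} bounds the size of a set each of whose points has a
low-degree polynomial peaking at it. Section~\ref{s:cells} associates a
pseudometric with an arrangement, in such a way that small balls are covered by
$O(1)$ cells and separated points have peak polynomials. In Section~\ref{s:trees}
we turn nets in these pseudometrics into trees. Each level is counted globally,
so no loss accumulates from one level to the next.
Sections~\ref{s:partition}--\ref{s:decomp} prove the four theorems, and
Section~\ref{s:open} lists open problems.

\section{A Packing Bound for Peak Polynomials}\label{s:pack}

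For $X\subseteq\R^d$, let $h_X(t)$ be the dimension of the space of restrictions to
$X$ of polynomials of degree at most $t$. As a function of $X$ it is monotone and
subadditive. By a theorem of Chardin~\cite{Chardin}, every irreducible variety
$V\subseteq\C^d$ of dimension $j$ satisfies
\begin{equation}\label{e:chardin}
h_{V\cap\R^d}(t)\le \deg V\cdot\binom{t+j}{j}.
\end{equation}
Hence $h_X(t)=O(t^k)$ for all $t\ge1$ and all subsets $X$ of a $k$-dimensional
point set. This is the only property of such sets that we use.

We begin with a weak form of Macaulay's classical bound on the growth of Hilbert
functions.

\begin{lemma}\label{l:growth}
For integers $t,E\ge1$ we have $h_X(t+E)\le e^{dE/t}h_X(t)$.
\end{lemma}

\begin{proof}
Fix a graded monomial order. Call a monomial \emph{standard} if, on $X$, it is not
a linear combination of earlier monomials. There are $h_X(t)$ standard monomials of
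degree at most $t$, and divisors of standard monomials are standard. Consider the
triples $(m,i,a)$ in which $m$ is standard of degree exactly $t$, $a\ge1$, and
$x_i^a$ divides $m$. The map $(m,i,a)\mapsto(m/x_i^a,i)$ is injective, so
$t\,(h_X(t)-h_X(t-1))\le d\,h_X(t-1)$. Thus $h_X(t)\le(1+d/t)h_X(t-1)$. Apply this
with $t+1,\dots,t+E$ in place of $t$.
\end{proof}

The proof of the next lemma combines a rescaling in the manner of
Barthe~\cite{Barthe} and Forster~\cite{Forster} with the trace bound for the rank
of a matrix (see, e.g.,~\cite{Alon}). Peaking polynomials have been used to bound
separated sets in approximation theory, for example by Dai and Prymak~\cite{DP}.
Here we require only a drop by a factor of two, relative to an arbitrary weight.

\begin{lemma}[Packing lemma]\label{l:pack}
Let $X\subset\R^d$ be finite and nonempty, let $w\colon X\to(0,\infty)$, and let
$E\ge1$ be an integer. Suppose that for every $y\in X$ there is a polynomial $p_y$
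of degree at most $E$ with $p_y(y)=w(y)$ and $|p_y(z)|\le w(z)/2$ for all
$z\in X\setminus\{y\}$. Then $|X|<2h_X(4dE)$.
\end{lemma}

\begin{proof}
Put $t=4dE$ and suppose that the conclusion fails. Let $Y\subseteq X$ be a minimal
nonempty set with $|Y|\ge2h_Y(t)$, and put $r=h_Y(t)\ge1$. Every proper subset
$Y'$ of $Y$ has $|Y'|\le2h_{Y'}(t)$, and so
\begin{equation}\label{e:dense}
r-h_{Y\setminus Z}(t)\le|Z|/2\qquad\text{for all }Z\subseteq Y.
\end{equation}
Let $M$ be a $|Y|\times r$ matrix whose columns form a basis of the restrictions to
$Y$ of the polynomials of degree at most $t$. The rows indexed by $Y'\subseteq Y$
have rank $h_{Y'}(t)$.

We first rescale the rows. For $\lambda\in[0,\infty)^Y$, write
$\lambda(Z)=\sum_{y\in Z}\lambda_y$, let $D$ be the diagonal matrix with entries
$e^{-\lambda_y/2}$, and put
\[
F(\lambda)=\ln\det(M^TD^2M)+\tfrac23\lambda(Y)
=\ln\sum_{A}\det(M_A)^2e^{-\lambda(A)}+\tfrac23\lambda(Y).
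\]
The second equality is the Cauchy--Binet formula, with $A$ running over the row
bases of $M$. Choose a row basis $A$ greedily, in order of increasing $\lambda_y$.
For each $u\ge0$, the set $Z=\{y\mid\lambda_y>u\}$ satisfies
$|A\cap Z|=r-h_{Y\setminus Z}(t)\le|Z|/2$, by~\eqref{e:dense}. Integrating over $u$
gives $\lambda(A)\le\lambda(Y)/2$. Therefore $F(\lambda)-\lambda(Y)/6$ is bounded
from below, and $F$ attains its minimum.

Fix a minimizer, and let $K=DM(M^TD^2M)^{-1}M^TD$ be the orthogonal projection onto
the column space of $DM$. We have $0\le\partial F/\partial\lambda_y=\frac23-K_{yy}$
for every $y$. Also $\sum_{y,z}K_{yz}^2=\tr K=r$.

Now define a matrix $G$ by $G_{yz}=K_{yz}\,p_y(z)/w(z)$ for $y,z\in Y$. Then
$\tr G=r$, and
\[
\sum_{y,z}G_{yz}^2\le\frac14\sum_{y,z}K_{yz}^2+\frac34\sum_yK_{yy}^2
\le\frac r4+\frac r2=\frac{3r}4 .
\]
Every square matrix satisfies $(\tr G)^2\le\rank G\cdot\sum G_{yz}^2$, since
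$|\tr G|$ is at most the sum of the singular values. So $\rank G\ge4r/3$.

On the other hand, row $y$ of $K$ has the form $(D_{zz}q_y(z))_z$ with
$\deg q_y\le t$. After we multiply column $z$ of $G$ by $w(z)/D_{zz}$, row $y$
lists the values of $p_yq_y$ on $Y$. By Lemma~\ref{l:growth},
$\rank G\le h_Y(t+E)\le e^{1/4}r<4r/3$, a contradiction.
\end{proof}

\section{Cells of Constant Complexity}\label{s:cells}

In this section $S\subset\Pi$ is a finite, nonempty, linearly ordered set of
nonzero polynomials, and $U\subseteq\R^d$ is the set where none of them vanishes.
The \emph{sign vector} of $x\in U$ is $(\sgn g(x))_{g\in S}$. All constants in this
section depend only on $L$.

\paragraph{The pseudometric.}
A \emph{basis} is a subset $A\subseteq S$ that is a basis of the linear span of
$S$. Let $\det A$ be its determinant in some fixed coordinates on that span. Put
\[
f_A=\det A\prod_{g\in S\setminus A}g,\qquad w=\max_A|f_A|,\qquad u_A=|f_A|/w .
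\]
Each $f_A$ is a polynomial of degree at most $\Delta|S|$, and $w>0$ on $U$. For
$y,z\in U$ let
\[
\delta(y,z)=\delta_S(y,z)=\max_A|u_A(y)-u_A(z)|\le1 .
\]

\paragraph{The cell of a point.}
Fix $y\in U$. Let $A=\{g_1,\dots,g_l\}$, $l\le L$, be the lexicographically first
basis with $u_A(y)=1$. (This is the maximum-determinant choice familiar from
Auerbach's lemma.) Write $\hat g=g/g(y)$ and $\varphi_i=\hat g_i$. For $g\in S$,
define numbers $a_{gi}$, and functions $c_{gi}$ on $U$, by
\[
\hat g=\sum_{i=1}^l a_{gi}\varphi_i,\qquad c_{gi}=a_{gi}\varphi_i/\hat g .
\]
Then $\sum_ia_{gi}=1$ and $c_{gi}(y)=a_{gi}$. If $a_{gi}\ne0$, then
$A'=(A\setminus\{g_i\})\cup\{g\}$ is a basis, and Cramer's rule gives
\begin{equation}\label{e:cramer}
c_{gi}=\pm f_{A'}/f_A .
\end{equation}
In particular, $|a_{gi}|\le1$. More generally, every basis $A'$ satisfies
\begin{equation}\label{e:det}
f_{A'}/f_A=\pm\det(c_{gi})_{g\in A',\,1\le i\le l}.
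\end{equation}

Call $g$ \emph{$j$-heavy} if $a_{gj}\ge1/L$. Every $g\in S$ is $j$-heavy for some
$j$, and $g_j$ is $j$-heavy. Put
\[
\alpha_{ji}=\max\{|a_{gi}|\mid g\in S\text{ is $j$-heavy}\},
\]
and let $I\subseteq S$ consist of one maximizer for each pair $(j,i)$, so that
$|I|\le L^2$. For $\lambda>0$, let $R_\lambda(y)\subseteq\R^{L-1}$ be the cell
given by
\[
\varphi_j>0,\qquad \alpha_{ji}|\varphi_i-\varphi_j|\le\lambda\varphi_j
\qquad(1\le i,j\le l).
\]
These are at most $L+2L^2$ linear inequalities. We write
$R(y)=R(y;S)=R_{1/(2L)}(y)$. As local coordinates we use the vector $\theta$ with
entries $\theta_{ji}=\alpha_{ji}(\varphi_i/\varphi_j-1)$, and $\|\cdot\|$ denotes
the maximum norm. Note that $\theta(y)=0$.

\begin{lemma}\label{l:local}
There is a constant $C_0\ge1$ such that the following hold.
\begin{enumerate}
\item[\rm(i)] Every $g\in S$ has the sign of $g(y)$ throughout $R(y)$.
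\item[\rm(ii)] If $z,z'\in U$ and $\|\theta(z)\|,\|\theta(z')\|\le1/(2L)$, then
$\delta(z,z')\le C_0\|\theta(z)-\theta(z')\|$.
\item[\rm(iii)] If $z\in U$ and $|c_{gi}(z)-a_{gi}|\le\eta\le1/(2L)$ for all
$g\in I$ and all $i$, then $\|\theta(z)\|\le4L\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be $j$-heavy, and put $b_i=a_{gi}\varphi_i/\varphi_j$. Since
$|a_{gi}|\le\alpha_{ji}$, we have $b_i=a_{gi}+\beta_i\theta_{ji}$ for numbers
$\beta_i\in[-1,1]$. So wherever $\|\theta\|\le1/(2L)$, the function
$\hat g/\varphi_j=\sum_ib_i$ takes values in $[\frac12,\frac32]$. This proves (i).

It also shows that $c_{gi}=b_i/\sum_{i'}b_{i'}$ is a bounded Lipschitz function of
$\theta$ on the cube $\|\theta\|\le1/(2L)$, with both bounds depending only on $L$.
By~\eqref{e:det}, the same is true of each $|f_{A'}/f_A|$. It is then true of their
maximum $w/|f_A|$, which is at least $1$, and hence of each quotient $u_{A'}$. This
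proves (ii).

For (iii), let $g\in I$ be the maximizer for $(j,i)$. Then, at the point $z$,
\[
|\theta_{ji}|=\Bigl|a_{gi}\frac{\varphi_i}{\varphi_j}-a_{gi}\Bigr|
=\frac{|a_{gj}c_{gi}-a_{gi}c_{gj}|}{|c_{gj}|}\le\frac{2\eta}{1/L-\eta}\le4L\eta .
\qedhere
\]
\end{proof}

Put $\eta_0=1/(32L^2)$. The next two lemmas deal with the points close to $y$ and
with those far from it.

\begin{lemma}\label{l:ball}
{\rm(i)} If $z\in U$ has the sign vector of $y$ and $\delta(y,z)\le\eta\le\eta_0$,
then $z\in R_{16L\eta}(y)\subseteq R(y)$.

{\rm(ii)} The points $z\in U$ with $\delta(y,z)\le\eta_0$ have at most $2^L$
distinct sign vectors.
\end{lemma}

\begin{proof}
Suppose that $\delta(y,z)\le\eta\le\eta_0$. If $a_{gi}\neq0$, then
by~\eqref{e:cramer} we have $|c_{gi}(z)|=u_{A'}(z)/u_A(z)$, while
$|a_{gi}|=u_{A'}(y)$ and $u_A(y)=1$. Hence, for all $g$ and $i$,
\[
\bigl||c_{gi}(z)|-|a_{gi}|\bigr|\le2\eta/(1-\eta)\le4\eta .
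\]
If the sign vectors of $y$ and $z$ agree, then $c_{gi}(z)$ has the sign of
$a_{gi}$ and all $\varphi_j(z)$ are positive. So (i) follows from
Lemma~\ref{l:local}(iii).

In general, $\sgn\hat g(z)=\sum_i\sgn(a_{gi}\varphi_i(z))\,|c_{gi}(z)|$. This
number is $\pm1$, and it differs from $\sum_ia_{gi}\sgn\varphi_i(z)$ by at most
$4L\eta_0<1$. It is therefore determined by the signs of
$\varphi_1(z),\dots,\varphi_l(z)$, which proves (ii).
\end{proof}

\begin{lemma}\label{l:peak}
There is a constant $c_0>0$ such that every $y\in U$ has a polynomial $p_y$ of
degree at most $2\Delta|S|$ with $p_y(y)=w(y)^2$ and
\[
|p_y(z)|\le w(z)^2\exp(-c_0\,\delta(y,z)^2)\qquad\text{for all }z\in U.
\]
\end{lemma}

\begin{proof}
Put
\[
\psi=\sum_{g\in I}\sum_{i=1}^l(c_{gi}-a_{gi})^2,\qquad
p_y=f_A^2\Bigl(1-\frac{\psi}{8L^3}\Bigr).
\]
By~\eqref{e:cramer}, each $f_A(c_{gi}-a_{gi})$ is a polynomial of degree at most
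$\Delta|S|$, bounded by $2w$ in absolute value. So $p_y$ is a polynomial of the
stated degree, $p_y(y)=w(y)^2$, and $p_y\ge-w^2/2$. Since $f_A^2\le w^2$, we get
$|p_y|/w^2\le\max\{\frac12,\,1-\psi/(8L^3)\}$ on $U$.

As $\delta\le 1$, it remains to show that $\delta(y,z)=O(\eta)$, where
$\eta=\sqrt{\psi(z)}$. This is trivial if $\eta>1/(8L^2)$. Otherwise, parts (iii)
and (ii) of Lemma~\ref{l:local} give $\delta(y,z)\le4LC_0\eta$.
\end{proof}

Although $\delta$ involves all of $S$, the cell $R(y;S)$ is determined by $y$ and
$O(1)$ members of $S$. The usual random sampling argument~\cite{CS} therefore
applies.

\begin{lemma}\label{l:sample}
Let $\mu$ be a probability distribution on a finite ordered set $H\subset\Pi$ whose
members do not vanish at $y$. Let $S$ be the set obtained in $N\ge1$ independent
draws from $\mu$. Then the expected $\mu$-measure of the set of polynomials
crossing $R(y;S)$ is at most $2L^2/N$.
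\end{lemma}

\begin{proof}
Make one more draw $g$, and put $S'=S\cup\{g\}$. If $g$ crosses $R(y;S)$, then
$R(y;S)\ne R(y;S')$, by Lemma~\ref{l:local}(i). Let $A$ and $I$ be defined for $y$
and $S'$. Deleting from $S'$ an element outside $A\cup I$ preserves the span and the
ratios of the remaining $f_{A'}(y)$. It therefore preserves $A$, the numbers
$\alpha_{ji}$, and the cell. So at most $L+L^2$ of the $N+1$ draws change the cell
when omitted. By symmetry, the last draw is one of them with probability at most
$(L+L^2)/(N+1)$.
\end{proof}

\section{Partition Trees with Low Crossing Number}\label{s:trees}

From now on, point sets may contain repeated points. Let $\ell\ge1$ be an integer
and let $m$ be a power of two. An \emph{$(\ell,m)$-tree} is a complete binary tree
with $m$ leaves, which hold disjoint sets of $\ell$ points each. Every node $v$
carries a cell that contains the set $P_v$ of points below $v$. The cells need not
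be nested or disjoint. We write $\kappa_T(g)$ for the number of nodes of a tree $T$
whose cells are crossed by $g$.

\paragraph{One tree for a given distribution.}
We first find a tree that is crossed little on average.

\begin{lemma}\label{l:avg}
Let $Q$ be a $k$-dimensional point set with $|Q|\ge2\ell m$. Let $\mu$ be a
probability distribution on a finite set $H\subset\Pi$ whose members vanish nowhere
on $Q$. In expected time polynomial in $|Q|$ and $|H|$, one can find an
$(\ell,m)$-tree $T$ on a subset of $Q$ with
\[
\sum_{g\in H}\mu(g)\kappa_T(g)=O\bigl(m\,(\ell/|Q|)^{1/k}\bigr).
\]
\end{lemma}

\begin{proof}
Put $r=|Q|/\ell$, and let $J\ge0$ be the largest integer with $8^{Jk}\le r$. Make
$8^J$ independent draws from $\mu$. For $0\le j\le J$, let $S_j$ be the set obtained
in the first $8^j$ draws, and let $\delta_j=\delta_{S_j}$. Put
\[
\xi_j=16L^2\,2^{J-j}\,8^{-j}.
\]
Call $y\in Q$ \emph{good} if, for every $j$, the polynomials crossing $R(y;S_j)$
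have measure at most $\xi_j$. By Lemma~\ref{l:sample} and Markov's inequality, a
given point fails to be good with probability at most $\sum_j2^{j-J}/8\le1/4$. So
with probability at least $1/2$, the set $Q'$ of good points has size at least
$|Q|/2$. We repeat the draws until it does.

\emph{Nets.} Put $\eta=\eta_0/4$ and $\delta_j^*=\max_{i\le j}2^{j-i}\delta_i$. Let
$Y_{J+1}=Q'$. For $j=J,\dots,0$, greedily choose a maximal set
$Y_j\subseteq Y_{j+1}$ whose pairwise $\delta_j^*$-distances exceed $\eta$. Give
each point of $Y_{j+1}$ a parent in $Y_j$ at $\delta_j^*$-distance at most $\eta$.

We claim that $|Y_j|=O(8^{jk})$. Let $p_{y,i}$ and $w_i$ be as in
Lemma~\ref{l:peak} for $S_i$, and put $e_i=4^{j-i}\lceil1/(c_0\eta^2)\rceil$. Any
two points $y\ne z$ of $Y_j$ satisfy $\delta_i(y,z)>2^{i-j}\eta$ for some $i\le j$,
and then $c_0e_i\delta_i(y,z)^2>1$. So the polynomials
$\prod_{i\le j}p_{y,i}^{e_i}$ and the weight $\prod_{i\le j}w_i^{2e_i}$ satisfy the
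hypothesis of Lemma~\ref{l:pack} on $Y_j$. The degree is
$O(\sum_{i\le j}8^i4^{j-i})=O(8^j)$, and the claim follows.

\emph{Classes.} Two points of $Q'$ belong to the same \emph{$j$-class} if they have
the same ancestor in $Y_j$ and the same sign vector with respect to $S_j$. The
$(j+1)$-classes refine the $j$-classes. The $\delta_j$-distance from a point to its
ancestor in $Y_j$ is at most $\sum_{i\ge j}2^{j-i}\eta\le\eta_0/2$. By
Lemma~\ref{l:ball}(ii), there are at most $2^L|Y_j|=O(8^{jk})$ $j$-classes. Each of
them has $\delta_j$-diameter at most $\eta_0$. By Lemma~\ref{l:ball}(i), it lies in
$R(y;S_j)$ for any of its members $y$. We assign one such cell to the class. As $y$
is good, this cell is crossed with probability at most $\xi_j$.

\emph{Balancing.} Order $Q'$ so that all classes are intervals. Cut off
$\lfloor|Q'|/(\ell m)\rfloor\ge r/(4m)$ consecutive blocks of $\ell m$ points, and
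build an $(\ell,m)$-tree on each block, respecting the order. A node $v$ receives
the cell of the $j$-class containing $P_v$, for the largest $j$ for which there is
such a class. If there is none, it receives $\R^{L-1}$. The \emph{cost} of a node is
the probability that its cell is crossed.

The nodes of height $b$ in all the trees correspond to at most $r/2^b$ disjoint
intervals. Let $j_b\in[0,J]$ be the largest integer with $8^{j_bk}\le r/2^b$. There
are $O(8^{j_bk})$ nodes of height $b$, and those contained in a $j_b$-class cost at
most $\xi_{j_b}$ each. For any other node of height $b$, let $j\le j_b$ be the
smallest index such that the node is not contained in a $j$-class. Its cost is at
most $16\xi_j$, because this number equals $\xi_{j-1}$ for $j\ge1$ and exceeds $1$
for $j=0$. The node contains a boundary between two consecutive $j$-classes, so
there are $O(8^{jk})$ such nodes for each $j$. Since $k\ge2$, the total cost at
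height $b$ is
\[
O\Bigl(\sum_{j\le j_b}8^{jk}\xi_j\Bigr)
=O\Bigl(8^{J(k-1)}\sum_{j\le j_b}(2/8^{k-1})^{J-j}\Bigr)
=O\bigl(r^{1-1/k}\,4^{j_b-J}\bigr).
\]
Each integer occurs as $j_b$ for at most $3k$ heights $b$. So all the trees together
cost $O(r^{1-1/k})$, and the cheapest one costs $O(mr^{-1/k})$.

Each $S_j$ has at most $|Q|^L$ bases, so all the distances, cells, and costs above
can be computed by brute force in polynomial time.
\end{proof}

\paragraph{A forest for all polynomials.}
We pass to the worst case by iterative reweighting~\cite{CW} on a test
set~\cite{Ma92}. As in~\cite{Ma93}, each round extracts an entire small tree.

\begin{lemma}\label{l:forest}
Let $P$ be a $k$-dimensional set of $n\ge2$ points. In expected polynomial time one
can find $(\ell,m)$-trees on disjoint subsets of $P$, omitting fewer than $2\ell m$
points in all, such that every $g\in\Pi$ satisfies
\[
\sum_T\kappa_T(g)=O\bigl((n/\ell)^{1-1/k}+m\log n\bigr).
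\]
\end{lemma}

\begin{proof}
In $\Pi\cong\R^L$, consider the arrangement of the hyperplanes
$\{g\mid g(p)=0\}$, $p\in P$, together with the $L$ coordinate hyperplanes. Its
closed faces are pointed cones. Let $H_0$ contain one nonzero polynomial from each
of its rays, so that $|H_0|=O(n^{L-1})$. By Carath\'eodory's theorem, applied in
the closure of the face containing $g$, we have:
\begin{itemize}
\item[$(*)$] Every $g\in\Pi$ is a positive combination of at most $L$ polynomials
$h\in H_0$, each satisfying $\sgn h(p)\in\{0,\sgn g(p)\}$ for all $p\in P$.
\end{itemize}
Choose $\beta>0$ smaller than all nonzero values $|h(p)|$ with $h\in H_0$ and
$p\in P$. No member of $H=\{h\pm\beta\mid h\in H_0\}$ vanishes at a point of $P$.

Give each member of $H$ weight $1$, and set $Q=P$. While $|Q|\ge2\ell m$, do the
following. Apply Lemma~\ref{l:avg} with $\mu$ proportional to the weights, remove
the points of the resulting tree $T$ from $Q$, and multiply the weight of each
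$h\in H$ by $1+\kappa_T(h)/(2m)$.

A round multiplies the total weight by $1+O((\ell/|Q|)^{1/k})$. In the $i$th round
from the end we have $|Q|\ge i\ell m$. So the final total weight $W$ satisfies
\[
\log W\le\log|H|+O\Bigl(\sum_{i\le n/(\ell m)}(im)^{-1/k}\Bigr)
=O\bigl(\log n+(n/\ell)^{1-1/k}/m\bigr).
\]
Since $\kappa_T(h)<2m$ and $1+x\ge2^x$ on $[0,1]$, every $h\in H$ has
$\sum_T\kappa_T(h)\le2m\log_2W$. This is the desired bound for the members of $H$.

Finally, intersect the cell of each node $v$ with the affine hull of $P_v$ in
$\R^{L-1}$. This adds at most $2L$ inequalities. Let $h\in H_0$, and suppose that
neither $h+\beta$ nor $h-\beta$ crosses the old cell. Then one of $h>\beta$,
$h<-\beta$, and $|h|<\beta$ holds throughout that cell. In the last case $h$
vanishes on $P_v$, and hence on the new cell. In all three cases, $h$ does not cross
the new cell.

If none of the polynomials $h$ in $(*)$ crosses the new cell, then each has the same
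sign throughout it as at a point of $P_v$. No two of these signs are opposite, so
$g$ does not cross the cell either. Thus the bound for $H$ extends to all of $\Pi$,
at the cost of a factor $2L$.
\end{proof}

\section{Constructing a Partition: Proof of Theorem~\ref{t:partition}}
\label{s:partition}

We run Lemma~\ref{l:forest} on random samples. The algorithm works in rounds, each
of which assigns at least half of the remaining points to cells. Let $Q$ be the set
of remaining points, and put $\rho=\lceil r|Q|/n\rceil$. If $\rho<8$, then $Q$
becomes the last part, with the cell $\R^{L-1}$.

Otherwise, draw a sample $X$ of $\rho\ell$ independent uniform points of $Q$, where
$\ell=\lceil C\log\rho\rceil$ and $C$ is a large constant. Unions of at most $\rho$
cells form a family of VC-dimension $O(\rho\log\rho)$. By the theorem of Vapnik and
Chervonenkis~\cite{VC}, with probability at least $1/2$, the fractions of $X$ and of
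$Q$ lying in any such union differ by at most $1/8$.

Apply Lemma~\ref{l:forest} to $X$ with $m=1$. We get $\rho-1$ cells, enclosing
disjoint groups of $\ell$ sample points, and every $g\in\Pi$ crosses
$O(\rho^{1-1/k}+\log(\rho\ell))=O(\rho^{1-1/k})$ of them. Each cell in turn now takes
unassigned points of $Q$ lying in it, until it has $\lceil8|Q|/\rho\rceil$ of them or
there are none left.

At most $\rho/8$ cells reach this quota. The others, at least
$7\rho/8-1\ge3\rho/4$ in number, cover at least $3/4$ of $X$, and all points of $Q$
in their union get assigned. So with probability at least $1/2$ we assign at least
half of $Q$. If we do not, we redo the round.

For the running time, we use the fact that a point can be located in an arrangement
of $O(\rho)$ hyperplanes in $\R^{L-1}$ in $O(\log\rho)$ time, after $\rho^{O(1)}$
preprocessing~\cite{Ch93}. We group the points of $Q$ by the faces of the
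arrangement of the hyperplanes that define the cells. Each cell then scans the faces
and takes its points from those it contains. A round thus costs
$O(|Q|\log\rho+\rho^{O(1)})$ expected time.

In round $i=0,1,\dots$ we have $|Q|\le n/2^i$ and $\rho=O(r/2^i)$. Summing over the
rounds gives $O(r)$ parts, crossing number $O(r^{1-1/k})$, and the claimed time. Each
part has at most $9n/r$ points. We split it into $O(1)$ parts of size at most $n/r$,
all with the same cell. \qed

\section{The Data Structure: Proof of Theorem~\ref{t:main}}\label{s:ds}

Let $g_1,\dots,g_s$ be the polynomials defining a query range $\gamma$. Call a cell
\emph{crossed} if some $g_i$ crosses it. If a cell is not crossed, then the input
points in it lie either all in $\gamma$ or all outside, and one of them tells us
which.

\subsection{Polynomial preprocessing time}

\begin{lemma}\label{l:base}
For a $k$-dimensional set of $n$ points, $\Gamma_{d,\Delta,s}$-range searching has a
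solution with $O(n)$ storage, $O(n^{1-1/k})$ query time, and expected polynomial
preprocessing time.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:forest} with $\ell=1$ and a power of two
$m=\Theta(\sqrt n/\log n)$. Each node $v$ stores its cell, the weight of $P_v$, and
one point of $P_v$. The omitted points are kept in a list and tested one by one.
There are $O(\sqrt n\log n)$ trees, and a query crosses $O(n^{1-1/k})$ of their
nodes.

We search each tree from the root. We descend to the children of a crossed node,
and we settle an uncrossed node or a leaf in constant time. The total time is
$O(n^{1-1/k}+\sqrt n\log n)$, which proves the lemma for $k\ge3$. The same structure
reports points in constant additional time each.

For $k=2$ we cannot afford to inspect all the roots. Pad the descriptions of their
cells to a common format, and regard them as points in $\R^{d'}$ for a constant
$d'\ge3$, weighted by the weights of the trees. Consider the set of descriptions of
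crossed cells, and the set of descriptions of uncrossed cells on which the formula
defining $\gamma$ is true. By quantifier elimination~\cite{BPR}, both sets belong to
$\Gamma_{d',\Delta',s'}$ for constants $\Delta'$ and $s'$. Formulas for them are
obtained in constant time, by substituting the coefficients of the $g_i$ into fixed
formulas.

We store the descriptions in the structure already obtained for dimension $d'$. It
reports the roots in the first set and sums the weights of those in the second. This
takes $O((\sqrt n\log n)^{1-1/d'})=O(\sqrt n)$ time, plus constant time for each of
the $O(\sqrt n)$ crossed roots. We then search only the trees with crossed roots.
\end{proof}

\subsection{Reducing the preprocessing time}

Fix $c\ge2$ such that the expected times in Theorem~\ref{t:partition} and
Lemma~\ref{l:base} are $O(n\log r+r^c)$ and $O(n^c)$, respectively. We build a
partition tree recursively. A node with $\nu\le\tau^{1/c}$ points is a leaf, and it
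holds the structure of Lemma~\ref{l:base}. At a node with more points we apply
Theorem~\ref{t:partition} with $r=\lceil\nu^{1/c}\rceil$. Each nonempty part becomes
a child, and we store its cell, its weight, and one of its points.

\paragraph{Storage and preprocessing.}
Every interior node has at least two children, so the storage is $O(n)$. A node at
depth $i$ has at most $n^{(1-1/c)^i}$ points. Hence the height of the tree is
$O(1+\log(\log n/\log\tau))$. The interior nodes at depth $i$ take
$O((1-1/c)^i\,n\log n)$ expected time in all, and these bounds sum to $O(n\log n)$.
Each leaf takes $O(\tau)$ expected time, for a total of $O(n\tau)$.

\paragraph{Query time.}
At an interior node we inspect all $O(r)$ children and recurse into the
$O(r^{1-1/k})$ crossed ones. We have $r=O(\nu^{1/2})=O(\nu^{1-1/k})$ and
$r^{1-1/k}(\nu/r)^{1-1/k}=\nu^{1-1/k}$. By induction, a subtree of height $b$ on $\nu$
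points is searched in time at most $C_1^{b+1}\nu^{1-1/k}$, for a constant $C_1$. At
the root this is $O(n^{1-1/k}(\log n/\log\tau)^B)$. \qed

\section{The Lower Bound: Proof of Theorem~\ref{t:lower}}\label{s:lower}

We follow Chazelle's method of averaging over random slabs~\cite{Ch89}. His point
set is random. We use a grid, as is done for hyperplane queries in~\cite{AC}, and we
take the slabs thinner than the grid spacing.

Let $q=\lfloor n^{1/d}\rfloor$. The set $P$ consists of the grid $\{1,\dots,q\}^d$
and $n-q^d$ further points on the $x_d$-axis above height $3q$. Write $x=(x',x_d)$,
put $\eta=1/(2\cdot6^d\sigma)$, and consider the slab
\[
\gamma=\{x\mid |x_d-a\cdot x'-b|\le\eta\},
\]
where $a\in[0,1]^{d-1}$ and $b\in[-dq,2q]$ are uniform and independent. The further
points never lie in $\gamma$. Each grid point lies in $\gamma$ with probability
exactly $\rho=2\eta/((d+2)q)$. We claim that
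\begin{equation}\label{e:gen}
|G|\cdot\Pr[G\subseteq\gamma]\le3^d\eta\rho
\qquad\text{for all $G\subseteq P$ with }|G|\ge2 .
\end{equation}

We may assume that $G$ lies in one of the slabs. Since $\eta<1/2$, the projection
$x\mapsto x'$ is then injective on $G$. Let $j\ge1$ be the affine dimension of the
image. Projecting further to $j$ suitable coordinates, we obtain a set
$G'\subset\mathbb Z^j$ of $|G|$ points that affinely spans $\R^j$. Choose
$p_0,\dots,p_j\in G'$ maximizing $D=|\det(p_1-p_0,\dots,p_j-p_0)|$. By maximality,
\[
G'\subseteq p_0+\Bigl\{\sum_i\lambda_i(p_i-p_0)\Bigm| |\lambda_i|\le1\Bigr\}.
\]
This set is covered by $3^j$ half-open parallelepipeds with $D$ lattice points each,
so $|G|\le3^jD$.

Now fix the entries of $a$ outside the $j$ chosen coordinates. The condition that
the preimages of $p_0,\dots,p_j$ lie in $\gamma$ confines $b$ and the other $j$
entries of $a$ to a set of volume $(2\eta)^{j+1}/D$. Hence
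$\Pr[G\subseteq\gamma]\le2\eta\rho/D$, and~\eqref{e:gen} follows.

By~\eqref{e:gen}, the expected number of points covered by the nonsingleton members
of $\G$ contained in $\gamma$ is at most $\sigma n3^d\eta\rho\le\rho q^d/2$. The
expected size of $P\cap\gamma$ is $\rho q^d$. So with positive probability, at least
$\rho q^d/2=\Omega(n^{1-1/d}/\sigma)$ points of $P\cap\gamma$ can be covered only by
singletons. Choose such a slab with no point of $P$ on its boundary. Tilting one of
its bounding hyperplanes slightly and adding $d-1$ distant facets turns it into a
simplex that contains the same points of $P$. \qed

\section{Decomposing an Arrangement: Proof of Theorem~\ref{t:decomp}}
\label{s:decomp}

We may assume that $\F$ contains the constant $1$. For $Z\subseteq\F$, let $X_Z$ be
the set of points of $\R^d$ at which exactly the members of $Z$ vanish. We decompose
each nonempty $X=X_Z$ separately, using Section~\ref{s:cells} with
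$S=\F\setminus Z$.

\paragraph{Covering.}
Put $\eta=\eta_0/(32LC_0)$. Let $Y\subseteq X$ be a finite set in which any two points
with the same sign vector are at $\delta$-distance more than $\eta$. Let
$Y'\subseteq Y$ be a maximal subset whose pairwise distances all exceed $\eta/2$.
Lemma~\ref{l:pack}, applied to a constant power of the polynomials of
Lemma~\ref{l:peak}, gives $|Y'|\le2h_X(t)$, where $t=O(N)$ does not depend on $Z$.
The points of $Y$ within distance $\eta/2$ of a given point of $Y'$ have distinct
sign vectors. So Lemma~\ref{l:ball}(ii) gives $|Y|\le2^{L+1}h_X(t)$.

We can therefore take $Y$ to be maximal. For $y\in Y$ let
\[
\omega_y=\{x\in\R^d\mid x\in R_{16L\eta}(y),\ g(x)=0\text{ for all }g\in Z\}.
\]
At most $L$ of the equations are needed, so $\omega_y$ is defined by $O(1)$ members of
$\Pi$. By Lemma~\ref{l:local}(i), every member of $\F$ has constant sign on
$\omega_y$, and $\omega_y\subseteq X$. By maximality and Lemma~\ref{l:ball}(i), the
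sets $\omega_y$ cover $X$.

\paragraph{Removing overlaps.}
Fix $y\in Y$, and suppose that $\omega_z$ meets $\omega_y$. Then $y$ and $z$ have the
same sign vector. By Lemma~\ref{l:local}(ii), both are within distance $16LC_0\eta$ of
a common point, so $\delta(y,z)\le\eta_0$. Hence $z\in R(y)$, by
Lemma~\ref{l:ball}(i). In the coordinates $\theta$ belonging to $y$, all such points
$z$ lie in the cube $\|\theta\|\le1/(2L)$. By Lemma~\ref{l:local}(ii) again, they are
more than $\eta/C_0$ apart there. So there are only $O(1)$ of them.

Order $Y$, and remove from each $\omega_y$ the $O(1)$ earlier sets that meet it. This
partitions $X$ into $O(h_X(t))$ sets from $\Gamma_{d,\Delta,s_0}$.

\paragraph{Counting.}
It remains to show that $\sum_Zh_{X_Z}(t)=O(N^d)$. Let $\V_d=\{\C^d\}$. Let
$\V_{j-1}$ consist of the irreducible components of the varieties $V\cap\{g=0\}$,
where $V\in\V_j$ and $g\in\F$ does not vanish identically on $V$. The members of
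$\V_j$ have dimension $j$, and by B\'ezout's inequality (see~\cite[Section~2]{MP})
their degrees sum to at most $(\Delta N)^{d-j}$.

Given $x\in X_Z$, choose $V\in\V_j$ containing $x$, with $j$ minimal. Then $Z$ is
exactly the set of members of $\F$ that vanish identically on $V$. So each $X_Z$ is
covered by some of these varieties, and no variety is used for two different sets
$Z$. By subadditivity and~\eqref{e:chardin},
\[
\sum_Zh_{X_Z}(t)\le\sum_{j=0}^d(\Delta N)^{d-j}\binom{t+j}{j}=O(N^d).
\]
This completes the proof. \qed

\section{Open Problems}\label{s:open}

\noindent(i) Can $O(n\log n)$ preprocessing time be combined with $O(n^{1-1/d})$
query time, as Chan~\cite{Chan} did for simplices? Our test set has size exponential
in $L$, namely $O(n^{L-1})$. We can afford it only on small subproblems, and each
level of subproblems costs a constant factor in the query time.

\medskip
\noindent(ii) Does Theorem~\ref{t:decomp} have an analogue for substructures? For
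example, can a single connected cell of an arrangement be decomposed into
$O(N^{d-1+\eps})$ pieces of constant complexity, in every dimension?
See~\cite{AES} for results on substructures in dimensions three and four.

\medskip
\noindent(iii) Theorem~\ref{t:lower} is tight only for linear storage. With storage
$\sigma n$, is there a semigroup lower bound of $\Omega(n^{1-1/d}/\sigma^{1/d})$ for
simplices, with no logarithmic loss?

\end{document}
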